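\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\fd{{\mathfrak d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}

\newtheorem{prop}{Proposition}

\begin{document}

\title[Exotic affine buildings]{Exotic affine buildings with non-discrete
cocompact automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This note is about how symmetric an affine building can be without
coming from an algebraic group.

Our affine buildings are thick, locally finite and irreducible. In
dimension at least three, Tits proved that they are all Bruhat-Tits
buildings \cite{tits2}. In dimension two there are three types,
$\tilde A_2$, $\tilde C_2$ and $\tilde G_2$, and each contains other
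buildings, which are called {\it exotic}. Ronan's construction
\cite{ronan1} gives many of them, with no control on their
automorphisms. Some exotic buildings have a discrete cocompact group of
automorphisms, see \cite{kantor} and the accounts in \cite{essert,stm}.

A cocompact group which is not discrete is a much stronger constraint.
Caprace and Monod showed that an exotic building has no closed amenable
cocompact group of automorphisms \cite{cm}. Radu showed that the
automorphism group of an exotic $\tilde A_2$-building is discrete as
soon as its type-preserving subgroup is transitive on the panels of each
type \cite{radu}. This raises the question whether a building with a
non-discrete cocompact automorphism group must be Bruhat-Tits. In type
$\tilde A_2$ the answer is no, by examples of Van Maldeghem from 1990
\cite{vm}. In the other two types the question has, as far as we know,
remained open.

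We settle it in both. {\it For every prime power $q$, there are
$2^{\aleph_0}$ pairwise non-isomorphic exotic buildings of type
$\tilde G_2$ and order $q$ whose automorphism group is non-discrete and
cocompact. The same is true in type $\tilde C_2$} (Propositions 3 and 7).
The group is even transitive on the special vertices of one type. As
explained in section 2, a Bruhat-Tits building is a family of quotients
of a unipotent group, parametrized by the product of a tree and a line.
We keep the unipotent group and deform the family. The resulting
buildings are told apart by a curve in a $p$-adic projective space, which
is a deformation of a conic or of a twisted cubic (Propositions 4 and 6).

Our examples can be made to agree with the Bruhat-Tits building of
$Sp_4$ or $G_2$ over any given $p$-adic field on all balls of a
prescribed radius (Proposition 2). This contrasts with the
local-to-global rigidity of the $p$-adic buildings of $SL_n$, $n\ge 4$,
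proved in \cite{st}. Their automorphism groups contain no lattice. So
they do not answer Steger's question, recorded in \cite{radu}, on exotic
buildings with a cocompact lattice.

\section{Bruhat-Tits buildings as families of quotients}

Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\cO$,
uniformizer $\pi$ and residue field of order $q$. Let $G=Sp_4(K)$ and
$d=2$, or let $G$ be the split group $G_2(K)$ and $d=3$. We put
$V=S^dK^2$, and denote by $\tau$ the natural representation of $GL_2(K)$
on $V$. Matrices are written in the monomial basis of $V$, whose
$\cO$-span is denoted by $V_\cO$.

Let $P=N\rtimes L$ be the maximal parabolic subgroup of $G$ whose Levi
factor $L\simeq GL_2(K)$ contains the root group of the short simple
root. The action $\sigma:L\to\Aut(N)$ is as follows.
\begin{itemize}
\item If $d=2$, then $N=V$ and $\sigma=\tau$.
\item If $d=3$, then $N=V\times K$ is the Heisenberg group of the
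$SL_2$-invariant symplectic form on $V$, with center $Z=K$. The
automorphism $\sigma(a)$ acts by $\det(a)^{-1}\tau(a)$ on $V$ and by
$\det(a)$ on $Z$.
\end{itemize}
Let $z\in L$ be the scalar matrix $\pi$. In both cases $\sigma(z)$
contracts $N$ to the identity.

We need some standard facts on the building $\Delta$ of $G$ (see
\cite{bt}, sections 7.3 and 7.6). Let $A$ be the standard apartment and
$o\in A$ the special vertex fixed by $G(\cO)$. Then $Y=L\cdot A$ is a
convex subcomplex of $\Delta$, and
$$Y\simeq T\times\RR,$$
where $T$ is the tree of $PGL_2(K)$. Each simplex of $Y$ lies over a
closed edge of $T$. We give the edges of $T$ length one and write
$o=(v_0,0)$, where $v_0$ is the class of the lattice $\cO^2$. We call the
direction of $\RR$ vertical, and orient it so that the upward rays tend
to the point at infinity fixed by $P$. There is a constant $c>0$ such
that
$$a\cdot(x,s)=(ax,\;s-c\val\det a)\qquad\forall a\in L.$$
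For $y\in Y$, let $N_y$ be the stabilizer of $y$ in $N$. It is a compact
open subgroup, it depends only on the open simplex containing $y$, and
$N_{ay}=\sigma(a)N_y$.

\begin{prop}
\begin{enumerate}
\item For $x\in T$, the groups $N_{(x,s)}$ increase with $s$. Their union
is $N$ and their intersection is trivial.
\item Each $N$-orbit in $\Delta$ meets $Y$ in exactly one point.
\end{enumerate}
\end{prop}

\begin{proof}
An element of $N_y$ fixes $y$ and the end point of the upward ray from
$y$, so it fixes this ray. The rest of (1) follows from
$N_{(x,s-2c)}=\sigma(z)N_{(x,s)}$.

The Iwasawa decomposition gives $\Delta=P\cdot A=N\cdot Y$. Suppose that
$ny=y'$ with $n\in N$ and $y,y'\in Y$. Then $n$ maps the upward ray from
$y$ isometrically onto the upward ray from $y'$. By (1) it fixes the far
points of the first ray, so $y=y'$.
\end{proof}

Thus $\Delta$ is the family of the quotients $N/N_y$, for $y\in Y$.

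\medskip
We now choose a discrete subgroup of $L$. Let $t=\diag(\pi,1)$ and
$t^*=\diag(1,\pi)$. These matrices send $v_0$ to two of its neighbors.
For each of the other $q-1$ neighbors, choose a $GL_2(\cO)$-conjugate of
$\left(\begin{smallmatrix}0&\pi\\1&0\end{smallmatrix}\right)$ sending
$v_0$ to it. Let $S$ be the set of these $q+1$ matrices. It is stable
under the involution $a\mapsto a^*=za^{-1}$, which exchanges $t$ and
$t^*$ and fixes the other elements.

A word $a_1\cdots a_k$ in $S$ is {\it reduced} if $a_{j+1}\ne a_j^*$ for
all $j$. This means that the path $v_0,\,a_1v_0,\,a_1a_2v_0,\dots$ does
not backtrack, so reduced words correspond bijectively to the vertices of
$T$. Let $\Gamma\subset L$ be the group generated by $S$. Each of its
elements is, in a unique way, the product of a power of $z$ and a reduced
word. Hence $\Gamma$ has the presentation
$$\Gamma=\langle\,S,z\;|\;z\text{ is central},\ aa^*=z
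\text{ for }a\in S\,\rangle .$$
It is transitive on the vertices of $T$, with stabilizer $\langle z\rangle$,
and it is cocompact on $Y$. It is also transitive on $L/GL_2(\cO)$. Since
$G=NL\,G(\cO)$, it follows that $\Gamma$ is transitive on the vertices of
$Y$ of the same type as $o$.

\section{Buildings defined from representations}

Let $m\ge 2$ be an integer and $u\in 1+p^m\ZZ_p$. Put
$$g=\diag(1,u,1)\quad\text{if }d=2,\qquad
g=\diag(1,u,u^{-1},1)\quad\text{if }d=3.$$
In the second case $g$ is symplectic, and we let it act trivially on $Z$.
So $g$ is always an automorphism of $N$. It commutes with $\sigma(t)$ and
$\sigma(z)$. By the presentation of $\Gamma$, there is a homomorphism
$\rho=\rho_u:\Gamma\to\Aut(N)$ such that
$$\rho(z)=\sigma(z),\qquad \rho(a)=g^{\nu(a)}\sigma(a)\quad\forall a\in S,$$
where $\nu(t)=1$, $\nu(t^*)=-1$, and $\nu(a)=0$ otherwise.

Fix a radius $R\ge 1$. For a vertex $v$ of $T$, let $Y_v\subset Y$ be the
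product with $\RR$ of the closed ball of center $v$ and radius $R+1$.

\medskip
\noindent{\sc Assumption on $m$}. {\it For all $u\in 1+p^m\ZZ_p$ and all
$y\in Y_{v_0}$, we have $g(N_y)=N_y$.}

\medskip
This holds for $m$ large. Indeed, up to powers of $\sigma(z)$ it involves
only finitely many compact open subgroups of $N$, and $g^{\pm1}$ tends to
the identity when $u$ tends to $1$.

For a vertex $v=\gamma v_0$ of $T$, with $\gamma\in\Gamma$, the
automorphism $h_v=\rho(\gamma)\sigma(\gamma)^{-1}$ of $N$ depends only on
$v$. If $w=\gamma av_0$ is a neighbor of $v$, then
$$h_w=h_v\cdot\sigma(\gamma)g^{\nu(a)}\sigma(\gamma)^{-1},$$
so that $h_w(N_y)=h_v(N_y)$ for all $y\in Y_v$. For a given $y$, the
vertices $v$ such that $y\in Y_v$ are those of a subtree. We can therefore
define
$$M_y:=h_v(N_y)\qquad\text{for any }v\text{ such that }y\in Y_v.$$
These groups satisfy assertion (1) of Proposition 1. Since
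$h_{\gamma v}=\rho(\gamma)h_v\sigma(\gamma)^{-1}$, they also satisfy
\begin{equation}\label{equiv}
M_{\gamma y}=\rho(\gamma)M_y\qquad\forall\gamma\in\Gamma.
\end{equation}

Let $X_u$ be the family of the quotients $N/M_y$. That is,
$$X_u=(N\times Y)/\sim,\qquad (n,y)\sim(n',y)\iff n^{-1}n'\in M_y .$$
This is the usual development of a simple complex of groups
(\cite{bh}, Chapter II.12). We write $[n,y]$ for the class of $(n,y)$, and
call the image of $\{n\}\times Y$ the {\it sheet} of $n$. The space $X_u$
inherits from $Y$ a decomposition into triangles, a type for each vertex,
and a piecewise Euclidean length metric. The projection $X_u\to Y$ does
not increase distances, so each sheet is an isometric copy of $Y$. Note
that $X_1=\Delta$.

\begin{prop}
The space $X_u$ is an affine building of the same type and order as
$\Delta$. Each of its balls of radius $R$ is isometric to a ball of
$\Delta$.
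\end{prop}

\begin{proof}
The map $[n,y]\mapsto[h_v(n),y]$ identifies the part of $\Delta$ over
$Y_v$ with the part of $X_u$ over $Y_v$. It preserves simplices, types and
lengths of paths. The star of a vertex of $X_u$ always lies over some
$Y_v$. So $X_u$ is a simplicial complex with the same vertex links as
$\Delta$.

Each sheet meets the sheet of $1$, hence $X_u$ is connected. Since
$M_{(x,s)}$ increases with $s$, the maps
$$[n,(x,s)]\mapsto[n,(x,s+r)],\qquad r\ge 0,$$
are well defined, and they give a homotopy starting from the identity. A
loop in $X_u$ is contained in finitely many closed simplices
$[n_j,\Sigma_j]$. For $r=2ck$ it is moved into the union of the simplices
$[n_j,z^{-k}\Sigma_j]$. By \eqref{equiv}, if $k$ is large then
$n_j\in M_y$ for all $j$ and all $y\in z^{-k}\Sigma_j$. The loop then lies
in the sheet of $1$, which is contractible. So $X_u$ is simply connected.

We now use Tits' local criterion (\cite{tits1}, see also \cite{ronan2},
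Theorem 4.9). It says that a simply connected two-dimensional complex
with three types of vertices, whose links are the generalized polygons
prescribed by an affine Coxeter diagram of rank three, is a building with
this diagram. This proves the first assertion.

A ball of radius $R$ in $X_u$ also lies over some $Y_v$, so it corresponds
to a ball of $\Delta$. Balls in affine buildings are convex, hence this
correspondence is an isometry.
\end{proof}

\begin{prop}
The group $\Aut(X_u)$ is non-discrete and cocompact. It is transitive on
the special vertices of the type of $o$.
\end{prop}

\begin{proof}
By \eqref{equiv}, the group $N\rtimes_\rho\Gamma$ acts on $X_u$ by
$$(n',\gamma)\cdot[n,y]=[\,n'\,\rho(\gamma)(n),\;\gamma y\,].$$
The quotient is $\Gamma\backslash Y$, which is compact and has only one
vertex of the type of $o$. The action of $N$ is faithful because the
groups $M_y$ have trivial intersection. The vertex $[1,o]$ is fixed by the
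infinite group $M_o$, so its stabilizer in $\Aut(X_u)$ is an infinite
compact group.
\end{proof}

\section{Limit curves}

It remains to show that the buildings $X_u$ are new. For this we attach
to $\rho$ a curve in $\PP V$. It is a $p$-adic counterpart of the curves
which Labourie attaches to deformations of Fuchsian representations
\cite{labourie}.

An end $e$ of $T$ is given by an infinite reduced word $a_1a_2\cdots$. Put
$$\gamma_k=a_1\cdots a_k,\qquad
P_k=g^{\nu(a_1)}\tau(a_1)\cdots g^{\nu(a_k)}\tau(a_k).$$
The matrix $P_k$ has entries in $\cO$. It is proportional to the action
of $\rho(\gamma_k)$ on $V$, and congruent to $\tau(\gamma_k)$ modulo $p^m$.

Since the word is reduced, $\gamma_k$ is non-zero modulo $\pi$, and so is
$P_k$. The lattices $P_kV_\cO$ decrease and all contain primitive vectors
of $V_\cO$. By compactness their intersection contains a primitive vector
$w_e$. Each $\tau(a_j)$ has rank one modulo $\pi$, so $\wedge^2P_k$ is
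divisible by $\pi^k$. Therefore
\begin{equation}\label{contract}
\cO w_e\subset P_kV_\cO\subset\cO w_e+\pi^kV_\cO .
\end{equation}
In particular
\begin{equation}\label{line}
\ell_e:=Kw_e=\{\,w\in V,\ \text{the sequence }P_k^{-1}w
\text{ is bounded}\,\}.
\end{equation}
The line $\ell_e$ depends continuously on $e$ by \eqref{contract}, and
$\ell_{\gamma e}=\rho(\gamma)\ell_e$ by \eqref{line}. So these lines form
a compact subset $\cC_u\subset\PP V$, invariant under $\rho(\Gamma)$.

Let $x_e\in\cO^2$ generate $\bigcap_k\gamma_k\cO^2$. The map
$e\mapsto[x_e]$ is the usual bijection from the ends of $T$ to $\PP^1(K)$.
For $u=1$ we can take $w_e=x_e^d$, so $\cC_1$ is the rational normal
curve. For any $u$, the congruence $P_k\equiv\tau(\gamma_k)$, together
with \eqref{contract} for $u=1$, shows that we can normalize $w_e$ so that
\begin{equation}\label{close}
w_e\equiv x_e^d\pmod{p^m}.
\end{equation}

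\begin{prop}
If $m$ is large enough, the following holds for all $u\in1+p^m\ZZ_p$.
\begin{enumerate}
\item The lines attached to three distinct ends are linearly independent.
\item The set $\cC_u$ contains a projective frame of $\PP V$. It also
contains a point whose coordinates in this frame are $[1:\zeta:\cdots]$,
with $K=\QQ_p[\zeta]$.
\end{enumerate}
\end{prop}

\begin{proof}
Using $\Gamma$, we may suppose in (1) that the center of the tripod
spanned by the three ends is $v_0$. Such triples $(e,e',e'')$ form a
compact set, on which $x_e^d\wedge x_{e'}^d\wedge x_{e''}^d$ does not
vanish. So its norm is bounded below, and (1) follows from \eqref{close}.

Any $d+2$ points of $\cC_1$ form a projective frame. The ratio of two
coordinates in this frame is a rational function of degree one on
$\cC_1$, so one of its values is a primitive element of $K$ over $\QQ_p$.
This proves (2) for $u=1$. Now (2) is an open condition on $d+3$ points of
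$\PP V$, and we conclude again by \eqref{close}.
\end{proof}

From now on we suppose $m$ to be that large. Let $D_u\subset GL(V)$ be
the group of linear maps preserving $\cC_u$.

\begin{prop}
If $u\ne1$, the group $D_u/K^*$ is countable.
\end{prop}

\begin{proof}
The group $D_u$ is closed in $GL(V)$, so it is a Lie subgroup over
$\QQ_p$ (\cite{serre}, Part II, Chapter V). Its Lie algebra $\fd$ is a
$\QQ_p$-subspace of ${\rm End}_K(V)$, stable under conjugation by
$\rho(\Gamma)$. It is enough to prove that $\fd$ consists of scalars,
since $K^*$ is then open in the second countable group $D_u$.

Up to a scalar, $\rho(t)$ acts on $V$ by
\begin{equation}\label{eigen}
\diag(\pi^2,u\pi,1)\qquad\text{or}\qquad\diag(\pi^3,u\pi^2,u^{-1}\pi,1).
\end{equation}
Let $E_{ij}$, $0\le i,j\le d$, be the elementary matrices. On the strictly
upper triangular matrices, conjugation by $\rho(t)$ has the following
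eigenvalues and eigenvectors:
$$\begin{array}{c|c|c}
u^{-1}\pi&u\pi&\pi^2\\ \hline
E_{01}&E_{12}&E_{02}
\end{array}\qquad\text{or}\qquad
\begin{array}{c|c|c|c}
u^{-1}\pi&u^2\pi&u\pi^2&\pi^3\\ \hline
E_{01},E_{23}&E_{12}&E_{02},E_{13}&E_{03}
\end{array}$$
The transposed matrices have the inverse eigenvalues, and the diagonal
matrices have eigenvalue $1$. As $m\ge2$ and $u\ne 1$, the number $u$ is
not a root of unity. So distinct eigenvalues have distinct norms in
$\QQ_p$, and hence distinct minimal polynomials over $\QQ_p$. It follows
that $\fd$ is the sum of its intersections with the eigenspaces.

Suppose that $\fd$ contains an eigenvector $B$ whose eigenvalue is not
$1$. The tables show that $B^2=0$, so $1+\lambda B\in D_u$ for all small
$\lambda\in\QQ_p$. Since $\cC_u$ spans $V$, there is an end $e$ with
$Bw_e\ne0$. The vectors $w_e$ and $Bw_e$ are independent, so the vectors
$w_e+\lambda Bw_e$ give infinitely many collinear points of $\cC_u$. This
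contradicts Proposition 4.

Thus $\fd$ consists of diagonal matrices. In particular it preserves the
line $\ell_{e}$ attached to the end $e=ttt\cdots$, which is a coordinate
line. Then it preserves $\ell_{\gamma e}$ for all $\gamma\in\Gamma$. The
orbit $\Gamma e$ is dense in the space of ends, so $\fd$ preserves every
line of $\cC_u$. Since $\cC_u$ contains a projective frame, $\fd$ consists
of scalars.
\end{proof}

\section{Isomorphisms}

A simplicial isomorphism between two of our buildings is an isometry,
since the links determine the angles of the triangles. So it acts on the
buildings at infinity, which are thick generalized $2d$-gons.

Every upward ray of $X_u$ eventually enters the sheet of $1$. These rays
thus define a single vertex $\xi$ of the polygon at infinity. Two of them
eventually coincide if and only if they lie over the same point of $T$.
In other words, $T$ is the tree attached to the panel at infinity $\xi$.
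Its ends are therefore in canonical bijection with the neighbors of $\xi$
in the polygon (\cite{ronan2}, Chapter 10). In particular $N$ fixes all
these neighbors.

\begin{prop}
Let $f:X_{u'}\to X_u$ be an isomorphism sending $\xi$ to $\xi$, and let
$\varphi$ be the induced automorphism of $T$. Denote by $\ell'_e$ the
lines of $\cC_{u'}$. Then there is a bijection $\Phi$ of $V$, semilinear
with respect to a $\QQ_p$-automorphism of $K$, such that
$$\Phi(\ell'_e)=\ell_{\varphi(e)}\qquad\text{for every end }e.$$
\end{prop}

\begin{proof}
We first show that $f$ maps sheets to sheets. The only ray from a point
of $X_u$ to $\xi$ is the upward one. So a geodesic line ending at $\xi$
has the form $s\mapsto[n_s,(x,s)]$. When $s\to-\infty$, the compact cosets
$n_sM_{(x,s)}$ decrease to a single element $n$. The line lies in the
sheet of $n$, and in no other.

The element $n$ depends continuously on the line. Indeed, a point
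$[n',y']$ close enough to $[n,y]$ satisfies $n'\in nM_y$, and $M_y$ is
arbitrarily small when $y$ is far down. Now two parallel lines bound a
flat strip, and $N$ is totally disconnected. So two lines ending at $\xi$
are parallel if and only if they lie in the same sheet. Hence $f$ maps
sheets to sheets.

We can thus write $f[n,y]=[F(n),f_n(y)]$, where $F$ is a bijection of $N$
and $f_n$ is an isometry of $Y$ commuting with the vertical translations.
Two sheets agree high enough above any given point, so $f_n$ does not
depend on $n$. It has the form $\bar f(x,s)=(\varphi(x),s+s_0)$. If $M'_y$
are the groups defining $X_{u'}$, we obtain
\begin{equation}\label{cosets}
n^{-1}n'\in M'_y\iff F(n)^{-1}F(n')\in M_{\bar f(y)}.
\end{equation}
In particular $F$ is a homeomorphism. Composing $f$ with an element of
$N$, we may suppose that $F(1)=1$.

\medskip
Next we recover the lines $\ell_e$ from the groups $M_y$. When $d=3$ we
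identify $\ell_e$ with the subgroup $\ell_e\times\{0\}$ of $N$. Let
$\delta_k=\gamma_k$ and $b=c$ if $d=2$, and let $\delta_k=z^k\gamma_k$ and
$b=3c$ if $d=3$. Then $\delta_k(v_0,s)=(v_k,s-bk)$, where
$v_k=\gamma_kv_0$ is the ray to $e$. Moreover $\rho(\delta_k)$ acts on $V$
as $P_k$ times a unit and, if $d=3$, on $Z$ as $\pi^{3k}$ times a unit. By
\eqref{line}, an element $n\in N$ lies in $\ell_e$ if and only if the
sequence $\rho(\delta_k)^{-1}n$ is bounded. By \eqref{equiv} this means
that
$$\ell_e=\bigcup_{s\in\RR}\ \bigcap_{k\ge0}M_{(v_k,\,s-bk)}.$$
The right hand side does not change if finitely many $k$ are omitted. So
the formula holds for a ray to $e$ with any origin. From \eqref{cosets} we
deduce that
$$F(n\ell'_e)=F(n)\ell_{\varphi(e)}\qquad\forall n\in N.$$

If $d=2$ we put $\Phi=F$. If $d=3$, we claim that
$$Z=\bigcup_{s\in\RR}\ \bigcap_{v}M_{(v,s)},$$
where $v$ runs over the vertices of $T$. The automorphisms $h_v$ are
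trivial on $Z$, so $Z\cap M_{(v,s)}=Z\cap N_{(v,s)}$. The group $SL_2(K)$
centralizes $Z$, preserves $s$, and has two orbits on the vertices of $T$.
So $Z$ is contained in the right hand side. Conversely, let $n$ belong to
the right hand side, and let $a=t^2z^{-1}\in\Gamma\cap SL_2(K)$. Then
$\rho(a)^kn$ is bounded for $k\in\ZZ$. The eigenvalues of $\rho(a)$ on $V$
have valuations $\pm1$ and $\pm3$, so $n\in Z$. This proves the claim. By
\eqref{cosets}, $F$ permutes the cosets of $Z$, and we let $\Phi$ be the
induced homeomorphism of $V=N/Z$.

\medskip
In both cases $\Phi(0)=0$ and $\Phi(w+\ell'_e)=\Phi(w)+\ell_{\varphi(e)}$.
Take $\alpha\in\ell'_e$ and $\beta\in\ell'_{e'}$, with $e\ne e'$. The point
$\Phi(w+\alpha+\beta)$ lies on the two non-parallel affine lines
$\Phi(w+\alpha)+\ell_{\varphi(e')}$ and $\Phi(w+\beta)+\ell_{\varphi(e)}$.
So does $\Phi(w+\alpha)+\Phi(w+\beta)-\Phi(w)$, and these two points are
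therefore equal. Hence $\Phi(w+\alpha)-\Phi(w)$ does not change when $w$
moves along a line $\ell'_{e'}$ with $e'\neq e$. These lines span $V$, so
$\Phi(w+\alpha)=\Phi(w)+\Phi(\alpha)$. It follows that $\Phi$ is additive.
Being continuous, it is $\QQ_p$-linear.

Finally we apply Proposition 4 (2) to $\cC_{u'}$. We get a basis
$\alpha_0,\dots,\alpha_d$ of $V$ such that $\cC_{u'}$ contains the lines
spanned by each $\alpha_i$, by $\sum\alpha_i$, and by a vector
$\alpha_0+\zeta\alpha_1+\cdots$. The vectors $\Phi(\alpha_i)$ form a
basis, and $\Phi(\lambda\alpha_i)=\theta_i(\lambda)\Phi(\alpha_i)$ for
some $\QQ_p$-linear bijections $\theta_i$ of $K$ with $\theta_i(1)=1$.
Since $\Phi$ maps the line spanned by $\sum\alpha_i$ to a line, the
$\theta_i$ are all equal to the same map $\theta$. The last of our lines
gives
$$\theta(\lambda\zeta)=\theta(\lambda)\theta(\zeta)\qquad\forall\lambda\in K.$$
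As $K=\QQ_p[\zeta]$, the map $\theta$ is a field automorphism, and $\Phi$
is $\theta$-semilinear.
\end{proof}

We can now prove our main result.

\begin{prop}
Suppose that $u\ne1$.
\begin{enumerate}
\item The group $\Aut(X_u)$ fixes $\xi$. In particular $X_u$ is exotic.
\item There are at most countably many $u'$ such that $X_{u'}\simeq X_u$.
\end{enumerate}
Hence the $X_u$ include $2^{\aleph_0}$ pairwise non-isomorphic exotic
buildings.
\end{prop}

\begin{proof}
The field $K$ has finitely many $\QQ_p$-automorphisms. By Proposition 5,
the semilinear bijections preserving $\cC_u$ therefore form a countable
group modulo scalars. The map $e\mapsto\ell_e$ is injective, so
Proposition 6 gives:

\medskip
$(*)$ {\it The stabilizer of $\xi$ in $\Aut(X_u)$ has countable orbits on
the neighbors of $\xi$.}

\medskip
For a vertex $\eta$ of the polygon at infinity, let
$E(\eta)\subset\Aut(X_u)$ be the group fixing $\eta$ and all its
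neighbors. Call $\eta$ {\it distinguished} if $E(\eta)$ is transitive on
the vertices opposite to $\eta$. The vertices opposite to $\xi$ are the
lower ends of the lines ending at $\xi$, and there is one for each sheet.
So $N$ is transitive on them, and $\xi$ is distinguished. We claim that it
is the only distinguished vertex.

Let $\eta$ be distinguished. Then $E(\eta)$ is transitive on the
non-backtracking paths of a given length $j\le2d$ which start with a given
edge $(\eta,\eta_1)$. Indeed, such a path extends to one of length $2d$.
The latter ends at a vertex opposite to $\eta$, and is determined by that
vertex and $\eta_1$.

Suppose that $\eta\ne\xi$ is not opposite to $\xi$. Apply this to the
paths made of the geodesic from $\eta$ to $\xi$ and one more edge. We see
that the stabilizer of $\xi$ in $E(\eta)$ is transitive on all the
neighbors of $\xi$ but one. Since $T$ has uncountably many ends, this
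contradicts $(*)$.

Suppose that $\eta$ is opposite to $\xi$, and let $\xi_1$ be a neighbor of
$\xi$. All the neighbors of $\xi_1$ but one are opposite to $\eta$, so
there is such a neighbor $\xi'\ne\xi$. It lies in the $E(\eta)$-orbit of
$\xi$, hence it is distinguished. Its distance to $\xi$ is $2<2d$, which
we have just excluded. This proves the claim.

The vertex $\xi$ of $X_{u'}$ is distinguished for every $u'$. So every
isomorphism $X_{u'}\to X_u$ sends $\xi$ to $\xi$. Taking $u'=u$ we get
(1), because the automorphism group of a Bruhat-Tits building is
transitive on the chambers at infinity.

For (2), consider a linear map of $V$ with eigenvalues
$\lambda_0,\dots,\lambda_d\in K^*$ of strictly increasing absolute values,
and put $\kappa=\lambda_1^2/(\lambda_0\lambda_2)$. This number does not
change when the map is multiplied by a scalar. By Proposition 5 it takes
countably many values on $D_u$. If $X_{u'}\simeq X_u$, Proposition 6 gives
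a semilinear map $\Phi$ such that $\Phi\rho_{u'}(t)\Phi^{-1}\in D_u$. The
associated field automorphism preserves absolute values and fixes $u'$. So
by \eqref{eigen} this element of $D_u$ has $\kappa=(u')^d$. This leaves
countably many possibilities for $u'$.
\end{proof}

Every prime power is the order of the residue field of some $K$, so this
proves the statement of the introduction. Together with \cite{tits2} and
\cite{vm}, it shows that an irreducible affine type of dimension at least
two contains an exotic building with non-discrete cocompact automorphism
group if and only if its dimension is two.

\medskip
\noindent{\it Remark}. Let $u\neq1$. Since $\Aut(X_u)$ fixes $\xi$, the
stabilizer of $[1,o]$ is contained in that of $[1,z^{-1}o]$. The inclusion
is strict because $M_o\ne M_{z^{-1}o}$. These two compact open subgroups
are conjugate, so $\Aut(X_u)$ is not unimodular and contains no lattice.

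\begin{thebibliography}{99}

\bibitem{bh}
Bridson M., Haefliger A.:
Metric spaces of non-positive curvature, Springer 1999.

\bibitem{bt}
Bruhat F., Tits J.: {\it Groupes r\'eductifs sur un corps local} I,
Publ. Math. IH\'ES {\bf 41} (1972), 5--251.

\bibitem{cm}
Caprace P.-E., Monod N.: {\it An indiscrete Bieberbach theorem: from
amenable CAT(0) groups to Tits buildings},
J. \'Ec. polytech. Math. {\bf 2} (2015), 333--383.

\bibitem{essert}
Essert J.: {\it A geometric construction of panel-regular lattices in
buildings of types $\tilde A_2$ and $\tilde C_2$}, arXiv:0908.2713.

\bibitem{kantor}
Kantor W.: {\it Generalized polygons, SCABs and GABs}, in Buildings and
the geometry of diagrams, Lecture Notes in Math. {\bf 1181}, Springer 1986,
79--158.

\bibitem{labourie}
Labourie F.: {\it Anosov flows, surface groups and curves in projective
space}, Invent. Math. {\bf 165} (2006), 51--114.

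\bibitem{radu}
Radu N.: {\it A homogeneous $\tilde A_2$-building with a non-discrete
automorphism group is Bruhat-Tits}, arXiv:1703.10495.

\bibitem{ronan1}
Ronan M.: {\it A construction of buildings with no rank 3 residues of
spherical type}, in Buildings and the geometry of diagrams, Lecture Notes
in Math. {\bf 1181}, Springer 1986, 242--248.

\bibitem{ronan2}
Ronan M.: Lectures on buildings, Academic Press 1989.

\bibitem{st}
de la Salle M., Tessera R.: {\it Local-to-global rigidity of Bruhat-Tits
buildings}, Illinois J. Math. {\bf 60} (2016), 641--654.

\bibitem{serre}
Serre J.-P.: Lie algebras and Lie groups, Lecture Notes in Math.
{\bf 1500}, Springer 1992.

\bibitem{stm}
Stamer F., Titz Mite T.: {\it On chamber-regular $\tilde C_2$-lattices},
arXiv:2511.08312.

\bibitem{tits1}
Tits J.: {\it A local approach to buildings}, in The geometric vein,
Springer 1981, 519--547.

\bibitem{tits2}
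Tits J.: {\it Immeubles de type affine}, in Buildings and the geometry of
diagrams, Lecture Notes in Math. {\bf 1181}, Springer 1986, 159--190.

\bibitem{vm}
Van Maldeghem H.: {\it Automorphisms of nonclassical triangle buildings},
Bull. Soc. Math. Belg. S\'er. B {\bf 42} (1990), 201--237.

\end{thebibliography}
\end{document}
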